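\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{background}[theorem]{Background}
\newtheorem{application}[theorem]{Application}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\rk}{\mathrm{rank}}
\newcommand{\im}{\mathrm{im}}
\newcommand{\QH}{\mathit{QH}}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\QSt}{\mathit{QSt}}

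\begin{document}

\title[Hamiltonian torsion]{Hamiltonian torsion and rational connectedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complex projective manifold is rationally connected if it has a Hamiltonian diffeomorphism of finite order with isolated fixed points. More generally, the class of a fibre of the maximal rationally connected fibration restricts nontrivially to the fixed locus of any finite order Hamiltonian diffeomorphism. We also obtain rational connectedness from maps with finitely many periodic points, provided that their iterates grow sublinearly.
\end{abstract}

\maketitle

\section{Overview}

\subsection{The connectedness problem}
Let $(M,\omega)$ be a closed connected symplectic manifold. Two kinds of Hamiltonian diffeomorphisms are expected to exist only if $M$ contains many holomorphic spheres: those with finitely many periodic points (the Chance--McDuff conjecture), and nontrivial ones of finite order \cite[Chapter 14, Problem 24]{mcduff-salamon}. The strongest conclusion usually drawn is uniruledness, which provides a sphere through one given point. The known projective examples with isolated fixed points are in fact rationally connected, so that one can prescribe two points. This leads to a sharper form of the expectation.

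\begin{conjecture} \label{th:conjecture}
Let $M$ be a complex projective manifold with a K\"ahler form, and $\phi$ a Hamiltonian diffeomorphism. Then $M$ is rationally connected in each of these cases:

(i) $\phi$ has finite order and finitely many fixed points.

(ii) $\phi$ has finitely many periodic points.
\end{conjecture}

The map $\phi$ is not required to preserve the complex structure. We will prove (i), in a stronger form which allows arbitrary fixed loci. We do not prove (ii) in full: our argument needs an additional hypothesis on the growth of the iterates.

\subsection{State of the art}
Following \cite{bswx}, call $M$ geometrically uniruled if, for every compatible almost complex structure $J$, each point lies on a nonconstant $J$-holomorphic sphere.

\begin{background}
For holomorphic $\bC^*$-actions with isolated fixed points, the Bia{\l}ynicki-Birula decomposition \cite{bb} shows that $M$ is even rational. The rational curves are closures of orbits. For general Hamiltonian circle actions, McDuff \cite{mcduff} used the Seidel representation to prove uniruledness. Both arguments need a connected group.
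\end{background}

\begin{background} \label{th:uniruled}
Polterovich \cite{polterovich} excluded Hamiltonian torsion when $\pi_2(M) = 0$. Atallah--Shelukhin \cite{atallah-shelukhin} excluded it on Calabi--Yau and negative monotone manifolds, and showed that it implies geometric uniruledness in the monotone case. There are parallel results of \c{C}ineli--Ginzburg--G\"urel \cite{cgg} and Shelukhin \cite{shelukhin-pr} for pseudo-rotations, which are maps with finitely many periodic points, all of whose iterates have the least homological count of fixed points allowed by the Arnold conjecture. Recently, Bai--Shelukhin--Wilkins--Xu \cite{bswx} proved that torsion and pseudo-rotations each imply geometric uniruledness, for all closed symplectic manifolds. These uniruledness proofs show that the quantum Steenrod power of the point class differs from the classical one. Such a statement cannot distinguish a rationally connected manifold from a ruled one such as $\bC P^1 \times K3$.
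\end{background}

\begin{background} \label{th:smith}
Let $B(\phi)$ be the total length of the finite bars in the Floer barcode with $\bF_p$-coefficients. Building on \cite{seidel15, shelukhin-zhao}, Shelukhin \cite{shelukhin-hz} proved that
\begin{equation} \label{eq:shelukhin}
B(\phi^p) \geq p\, B(\phi),
\end{equation}
and derived the Hofer--Zehnder conjecture for monotone manifolds with semisimple quantum cohomology. The inequality is vacuous for pseudo-rotations, where both sides vanish. Our main tool is a version with an additional term, and its proof adapts his deformation argument.
\end{background}

\subsection{Fibres and fixed points}
The role of the point class in Background \ref{th:uniruled} will be taken over by submanifolds from which holomorphic spheres cannot escape.

\begin{definition} \label{th:admissible}
Let $Z \subset M$ be a nonempty closed connected oriented submanifold, with Poincar\'e dual class $a \in H^*(M;\bZ)$. We call $Z$ admissible if:

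(i) for some compatible $J$, every $J$-holomorphic sphere which meets $Z$ is contained in $Z$;

(ii) every $x \in H^*(M;\bQ)$ with $x \cup a = 0$ restricts to zero on $Z$.
\end{definition}

\begin{example} \label{th:mrc-example}
If $M$ is projective, a very general fibre of its maximal rationally connected (MRC) fibration is admissible, see Lemma \ref{th:mrc}. The degree of $a$ is $2d$, where $d$ is the complex dimension of the base of that fibration. One has $d = 0$ exactly when $M$ is rationally connected, and $d = \dim_{\bC}(M)$ exactly when $M$ is not uniruled.
\end{example}

\begin{example} \label{th:product}
Let $M = X \times Y$, where $Y$ is not geometrically uniruled and $X$ is arbitrary. For a suitable product $J$ and $y \in Y$, the submanifold $X \times \{y\}$ is admissible.
\end{example}

Our main result is:

\begin{theorem} \label{th:torsion}
Let $Z$ be an admissible submanifold of a closed connected symplectic manifold, and $\phi$ a Hamiltonian diffeomorphism of finite order. Then $a$ has nonzero restriction to $H^*(\Fix(\phi);\bQ)$.
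\end{theorem}

If $Z$ is a point, this says that $\phi$ is the identity, which is the geometric conclusion of the torsion theorem in \cite{bswx}. From Example \ref{th:mrc-example} one gets:

\begin{corollary} \label{th:projective}
Let $M$ be a projective manifold with a K\"ahler form, whose MRC fibration has a base of dimension $d$. The fixed locus of any finite order Hamiltonian diffeomorphism has a component of real dimension at least $2d$. In particular, Conjecture \ref{th:conjecture}(i) holds.
\end{corollary}

\begin{example}
The bound is attained by a periodic rotation of the first factor in $\bC P^1 \times Y$, for $Y$ not uniruled. One cannot replace ``Hamiltonian'' by ``symplectic'', even for simply connected manifolds. Indeed, the product of a half-turn and a Nikulin involution acts on $\bC P^1 \times K3$ with $16$ fixed points.
\end{example}

\begin{application}
Let $M$ be projective, and $F$ a fixed component with $a|F \neq 0$. Then the class of every nonzero holomorphic form $\alpha$ on $M$ remains nonzero on $F$. To see this, resolve the MRC fibration as $M \xleftarrow{\mu} \tilde{M} \xrightarrow{\pi} Y$, with $\tilde{M}$ and $Y$ smooth projective, and $\mu$ an isomorphism near $Z$. By \cite[Theorem 7.1]{kollar86} and Hodge symmetry, $\mu^*\alpha = \pi^*\alpha_Y$ for some $\alpha_Y$. Choose $\eta$ so that $\alpha_Y \cup \eta$ is the point class of $Y$. The projection formula gives $\alpha \cup \mu_*\pi^*\eta = a$.
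\end{application}

\begin{application}
A finite order holomorphic isometry of a projective manifold can only be Hamiltonian if it acts trivially on the base of the MRC fibration. Indeed, by Theorem \ref{th:torsion}, each very general fibre must contain a fixed point. Similarly, take $Y$ as in Example \ref{th:product}, and a nontrivial symplectomorphism $\psi$ of $Y$ of finite order. Then $\mathit{id}_X \times \psi$ is not Hamiltonian for any $X$.
\end{application}

Next, consider Conjecture \ref{th:conjecture}(ii). Write $\gamma(\phi)$ for the spectral norm, and $\beta(\phi)$ for the length of the longest finite bar, both with $\bF_p$-coefficients. Each is bounded above by the Hofer norm $\|\phi\|$.

\begin{theorem} \label{th:growth}
Suppose that $M$ contains an admissible submanifold $Z \neq M$, and that the Hamiltonian diffeomorphism $\phi$ has finitely many periodic points. For every sufficiently large prime $p$, there is a $\kappa>0$ such that
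\begin{equation} \label{eq:growth}
\max\{\beta(\phi^{p^m}),\gamma(\phi^{p^m})\} \geq \kappa\, p^m \quad \text{for all } m \geq 1.
\end{equation}
\end{theorem}

No nondegeneracy is assumed. Since $\beta$ vanishes on the iterates of a pseudo-rotation, we get:

\begin{corollary} \label{th:sublinear}
Conjecture \ref{th:conjecture}(ii) holds if $\|\phi^k\| = o(k)$. It also holds if $\phi$ is a pseudo-rotation and $\gamma(\phi^k) = o(k)$ for arbitrarily large primes $p$.
\end{corollary}

The first hypothesis is satisfied by elements of compact subgroups of $\mathrm{Ham}(M)$. By subadditivity, it holds whenever some sequence of iterates $\phi^{k_j}$, $k_j \rightarrow \infty$, stays bounded in the Hofer norm. We do not know whether it is automatic for maps with finitely many periodic points.

\subsection{Idea of the proof}
Quantum product with $a$ is an endomorphism of Floer cohomology, which does not decrease the action. We measure by how much it increases the action, taking the sum $h(\phi)$ of the valuations of its elementary divisors. A Lusternik--Schnirelmann argument shows that $h(\phi)>0$ if $a$ vanishes near the fixed locus. In the other direction, $h(\phi)$ is at most a fixed multiple of $\gamma(\phi)$.

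The main step is to add this quantity to \eqref{eq:shelukhin}:
\begin{equation} \label{eq:idea}
2B(\phi^p) + h(\phi^p) \geq p \big( 2B(\phi) + h(\phi) \big).
\end{equation}
The difficulty is that the product with $a$ has no evident extension to $\bZ/p$-equivariant Floer cohomology, because a single marked point on a cylinder destroys the rotational symmetry. However, $h$ can be computed from the kernel and image of that product alone. For admissible $Z$, those consist of the classes supported away from $Z$ and near $Z$, respectively. Quantum Steenrod operations preserve both, since spheres cannot leave $Z$, and that is enough to prove \eqref{eq:idea}. Applying it along the tower $\phi,\phi^p,\phi^{p^2},\dots$ turns any positive initial value into linear growth, which is impossible for a map of finite order.

\section{Valuations of determinants}

\subsection{Normed spaces}
For a field $K$, let $\Lambda_K$ be the Novikov field of series $\sum_i c_i T^{\lambda_i}$, with $c_i \in K$ and real $\lambda_i \rightarrow \infty$. Write $v$ for its valuation. Norms will be written additively. By a norm on a finite-dimensional $\Lambda_K$-vector space, we mean a function $c$ with values in $\bR \cup \{\infty\}$ which admits an orthonormal basis $(e_i)$:
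\begin{equation}
c\big(\textstyle\sum_i \lambda_i e_i\big) = \min_i v(\lambda_i).
\end{equation}
Any linear map between normed spaces is diagonal in suitable orthonormal bases. This follows from Gaussian elimination, where one always pivots at an entry of least valuation (see \cite{usher-zhang} for a systematic treatment). Consequently, subspaces inherit norms, and so do quotients, where one maximizes over representatives. An orthonormal basis of a subspace, together with norm-preserving lifts of an orthonormal basis of the quotient, is an orthonormal basis.

For a map $f: V \rightarrow V'$ of rank $r$ between normed spaces, set
\begin{equation} \label{eq:d}
D(f) = v\big(\det(V/\ker(f) \rightarrow \im(f))\big) = \min\, \{ v(\Delta) : \Delta \text{ an $r \times r$ minor of } f\}.
\end{equation}
Both expressions use orthonormal bases and are independent of their choice. One sees that they agree by diagonalizing $f$.

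\begin{lemma} \label{th:elementary}
(i) If $c(f(x)) \geq c(x) + \epsilon$ for all $x$, then $D(f) \geq r\epsilon$.

(ii) If $f$ is injective and $c(f(x)) \leq c(x) + \epsilon$ for all $x$, then $D(f) \leq r\epsilon$.

(iii) If $f$ is surjective and $g$ is injective, then $D(g f) = D(g) + D(f)$.
\end{lemma}

The first two parts are clear for diagonal matrices, and the third is multiplicativity of determinants.

\subsection{Complexes}
Let $C$ be a normed space with a differential $d$ which does not decrease $c$. Its cohomology $H(C)$ is a subquotient, hence normed. The valuations of the nonzero entries in a diagonalization of $d$ are the bar lengths, so $D(d)$ is the total bar length.

\begin{lemma} \label{th:complex}
Let $W$ and $A$ be normed spaces.

(i) Suppose that $\iota: W \rightarrow C$ satisfies $d\iota = 0$, and induces an injection $[\iota]: W \rightarrow H(C)$. Then the map $(d,\iota): C \oplus W \rightarrow C$ has $D(d,\iota) = D(d) + D([\iota])$.

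(ii) Suppose that $\pi: C \rightarrow A$ satisfies $\pi d = 0$, and induces a surjection $[\pi]: H(C) \rightarrow A$. Then the map $(d,\pi): C \rightarrow C \oplus A$ has $D(d,\pi) = D(d) + D([\pi])$.
\end{lemma}

\begin{proof}
In (i), we have to compute the determinant of
\begin{equation}
(C/\ker d) \oplus W \longrightarrow \im(d) + \im(\iota).
\end{equation}
This map takes the first summand isomorphically to $\im(d)$, and the induced map of quotients is $W \rightarrow \im([\iota])$. In adapted orthonormal bases it is therefore block triangular, with those two diagonal blocks.

In (ii), the relevant map is
\begin{equation}
C/(\ker d \cap \ker \pi) \longrightarrow \im(d) \oplus A.
\end{equation}
It takes the subspace $\ker d/(\ker d \cap \ker \pi) = H(C)/\ker[\pi]$ isomorphically to $A$, and induces $C/\ker d \rightarrow \im(d)$ on quotients. The same reasoning applies.
\end{proof}

\subsection{The equivariant parameter}
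Fix an odd prime $p$. We use the rings
\begin{equation}
\Lambda = \Lambda_{\bF_p} \;\subset\; \Lambda_{\bF_p[[t]]} \;\subset\; \hat\Lambda = \Lambda_{\bF_p((t))},
\end{equation}
where the middle one consists of the series whose coefficients lie in $\bF_p[[t]]$. Setting $t = 0$ gives a ring homomorphism $\Lambda_{\bF_p[[t]]} \rightarrow \Lambda$, which does not decrease $v$.

For a normed $\Lambda$-vector space $V$, define
\begin{equation}
\hat{V} = (V \otimes_\Lambda \hat\Lambda) \oplus \theta (V \otimes_\Lambda \hat\Lambda),
\end{equation}
where $\theta$ is an odd variable with $\theta^2 = 0$. If $(e_i)$ is an orthonormal basis of $V$, we declare $(e_i,\theta e_i)$ to be one of $\hat{V}$. Given $f: V \rightarrow V'$, call a $\hat\Lambda$-linear map $\hat{f}: \hat{V} \rightarrow \hat{V}'$ a deformation of $f$ if its matrix has entries in $\Lambda_{\bF_p[[t]]}$, and if, up to signs of rows and columns,
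\begin{equation} \label{eq:deformation}
\hat{f}\,|_{t=0} = \begin{pmatrix} f & 0 \\ \ast & f \end{pmatrix}.
\end{equation}

\begin{lemma} \label{th:specialize}
If $\hat{f}$ is a deformation of $f$ with $\rk(\hat{f}) = 2\,\rk(f)$, then $D(\hat{f}) \leq 2D(f)$.
\end{lemma}

\begin{proof}
Take a minor $\Delta$ which realizes the minimum in \eqref{eq:d}. Using the same rows and columns in both blocks gives a minor $\hat\Delta$ of $\hat{f}$, of size $\rk(\hat{f})$, which reduces to $\pm\Delta^2$ at $t = 0$. Hence $D(\hat{f}) \leq v(\hat\Delta) \leq 2v(\Delta)$.
\end{proof}

Finally, define $V^{(p)}$ in the same way as $\hat{V}$, but extending scalars along the Frobenius map $\Lambda \rightarrow \hat\Lambda$, $\lambda \mapsto \lambda^p$. A linear map $f$ induces a map $f^{(p)}$, whose matrix consists of two copies of the entrywise $p$-th power of that of $f$. Since Frobenius is a field homomorphism which multiplies $v$ by $p$,
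\begin{equation} \label{eq:frobenius}
D(f^{(p)}) = 2p\, D(f).
\end{equation}

\section{The iteration inequality}

\subsection{Floer-theoretic input} \label{sec:input}
We begin by listing the results that we take from the literature. Their original versions, under various restrictions on $M$, are cited individually. For arbitrary closed $M$ we rely on the integral Floer theory of Bai--Xu \cite{bai-xu}; see also \cite[Sections 2--3]{bswx}, whose cohomological conventions we follow. None of those foundations are reproved here.

Hamiltonians are one-periodic in time, and we reparametrize time where necessary to keep them so. Write $\phi_H$ for the time-one map and $\|H\| = \int_0^1 (\max H_s - \min H_s)\,ds$. The Hamiltonians $H \# K$ and $\bar{H}$ generate the composite and inverse flows, and $H^{(k)}(s,x) = kH(ks,x)$ generates $\phi_H^k$. We call $H$ nondegenerate if all fixed points of $\phi_H$ are.

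Let $\QH = H^*(M;\Lambda)$, with its quantum product $\ast$, and the norm $v$ for which any basis of $H^*(M;\bF_p)$ is orthonormal. For nondegenerate $H$, the Floer complex $\CF(H)$ is a $\bZ/2$-graded $\Lambda$-vector space with one generator for each contractible one-periodic orbit. It is normed by the action, which the differential increases. The Piunikhin--Salamon--Schwarz (PSS) chain maps
\begin{equation} \label{eq:pss}
\QH \longrightarrow \CF(H) \longrightarrow \QH
\end{equation}
identify its cohomology with $\QH$. This gives a second norm $c(\cdot,H)$ on $\QH$, whose values are the spectral invariants. Let $\beta_1(H) \geq \beta_2(H) \geq \cdots$ be the bar lengths, followed by zeros, and $B(H)$ their sum.

\smallskip
(F1) \emph{Spectral invariants} \cite{schwarz, oh}. For $x \neq 0$, the difference $c(x,H) - c(x,H')$ lies between $\int \min(H-H')$ and $\int \max(H-H')$, so $c$ extends continuously to all $H$. One has
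\begin{equation} \label{eq:triangle}
c(x,0) = v(x), \qquad c(x \ast y,H \# K) \geq c(x,H) + c(y,K).
\end{equation}
For nondegenerate $H$, the number $c(x,H)$ lies in a countable set which depends only on $x$ and on the actions of the capped orbits. If $f$ is a Morse function and $x \in H^*(M;\bF_p)$ vanishes on $\{f<b\}$, then $c(x,\epsilon f) \geq \epsilon b$ for all small $\epsilon>0$.

\smallskip
(F2) \emph{Bar lengths} \cite{usher-zhang, shelukhin-hz}. One has $|\beta_i(H) - \beta_i(H')| \leq \|H-H'\|$, so the $\beta_i$ extend to all $H$, and $\beta_i(0) = 0$. Suppose that $\phi_H$ has finitely many fixed points, and let $N(\phi_H)$ be the total dimension of the local Floer cohomology of the contractible ones. Then at most $(N(\phi_H) - \dim \QH)/2$ of the $\beta_i(H)$ are nonzero.

\smallskip
(F3) \emph{Loops} \cite{seidel97}. If $\phi_H = \phi_{H'}$, then $\beta_i(H) = \beta_i(H')$, and there is an invertible $S \in \QH$ with $c(x,H') = c(S \ast x,H)$ for all $x$. This comes from transporting orbits and trajectories by the Hamiltonian loop which relates the two flows.

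\smallskip
(F4) \emph{Quantum operations} \cite{wilkins, seidel-wilkins}. The quantum Steenrod operation $\QSt: \QH \rightarrow \widehat{\QH}$ is additive, and satisfies $\QSt(\lambda x) = \lambda^p \QSt(x)$. On $H^*(M;\bF_p)$, both $\ast$ and $\QSt$ are series in nonnegative powers of $T$, whose constant terms are the cup product and the total Steenrod power.

They can be computed in Morse cohomology, using any compatible $J$. One may choose separate Morse functions for the inputs and the output, except that the $p$ inputs of $\QSt$ use the same one. The $T^E$ coefficient counts genus zero stable $J$-holomorphic maps of area $E$, together with ascending gradient half-lines which run from each input critical point to the curve, and from the curve to the output critical point. (For $\QSt$ there is also a parameter in $E\bZ/p$.) Transversality is achieved by abstract perturbations, so that $J$ is unchanged and empty moduli spaces contribute zero.

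\smallskip
(F5) \emph{The equivariant complex} \cite{seidel15, shelukhin-zhao}. Suppose that $H$ and $H^{(p)}$ are nondegenerate, and write $(C,d)$ for $\CF(H^{(p)})$. The $\bZ/p$-equivariant Tate complex is $\hat{C}$, with a differential $\hat{d}$ which does not decrease the norm and is a deformation of $d$ in the sense of \eqref{eq:deformation}. The maps \eqref{eq:pss} for $H^{(p)}$ have deformations which are chain maps, and which identify the cohomology of $\hat{C}$ with $\widehat{\QH}$. Denote the resulting norm on $\widehat{\QH}$ by $\hat{c}$.

\smallskip
(F6) \emph{Localization} \cite{seidel15, shelukhin-zhao, shelukhin-hz}. In the same situation, $D(\hat{d}) = 2p\,B(H)$. Moreover, if $(x_i)$ is a homogeneous basis of $\QH$ which is orthonormal for $c(\cdot,H)$, then $(\QSt(x_i),\theta\QSt(x_i))$ is an orthonormal basis for $\hat{c}$. These are the consequences for barcodes of the equivariant pair-of-pants product, which is a filtered equivalence from the Tate complex of $\CF(H)^{\otimes p}$ to $\hat{C}$, and which corresponds to $\QSt$ under the PSS maps.

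\smallskip
The quantities in Theorem \ref{th:growth} are $\beta(\phi_H) = \beta_1(H)$ and
\begin{equation}
\gamma(\phi) = \inf\, \{ -c(1,H) - c(1,\bar{H}) \;:\; \phi_H = \phi \}.
\end{equation}
By (F1), $\gamma$ is subadditive and bounded by the Hofer norm.

\subsection{Supports}
From now on, fix an admissible $Z \neq M$, with inclusion $i: Z \rightarrow M$. Over any field, the Gysin map $i_*$ has the same rank as $i^*$, and $i_*i^*x = \pm x \cup a$. Definition \ref{th:admissible}(ii) therefore says that $i^*$, $i_*$ and $\cdot \cup a$ all have the same rank $r \geq 1$ over $\bQ$. The same is then true over $\bF_p$ for all large $p$, and we only consider such primes. Define
\begin{equation}
I = \ker(i^*) \subset \QH, \qquad A = \QH/I, \qquad W = \im(i_*) \subset \QH.
\end{equation}
These spaces are defined over $\bF_p$, and cup product with $a$ is an isomorphism $A \rightarrow W$. Note that $W$ is also the kernel of restriction to $M \setminus Z$.

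\begin{lemma} \label{th:support}
(i) $\QSt(I) \subset \hat{I}$ and $\QSt(W) \subset \hat{W}$.

(ii) $\QH \ast a \subset W$ and $I \ast a = 0$.
\end{lemma}

\begin{proof}
It is enough to consider classes with $\bF_p$-coefficients, and to check the statements for the terms of area at most $E$, where $E$ is arbitrary. Use $J$ from Definition \ref{th:admissible}(i). By a curve we mean the image of a genus zero stable $J$-holomorphic map of area at most $E$, which may be a point. Since a curve is connected, it lies in $Z$ as soon as it meets $Z$.

Fix a closed tubular neighbourhood $V$ of $Z$. There is a smaller closed tubular neighbourhood $U$ such that
\begin{equation} \label{eq:trapped}
\text{every curve which meets $U$ is contained in the interior of $V$.}
\end{equation}
Otherwise, Gromov compactness would produce a curve which meets $Z$ but is not contained in it.

Choose a Morse function $f$ with $U = \{f \leq 1\}$ and $V = \{f \leq 2\}$, and without critical values in $[1,2]$. A class in $I$ is represented by a Morse cocycle for $f$ consisting of critical points outside $V$. The ascending half-lines from those points stay outside $V$. A class in $W$ is represented by a Morse cocycle for $-f$ consisting of critical points in $U$, and the ascending half-lines of $-f$ from those points stay in $U$.

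Suppose that an input is of the first kind, and use $f$ for the output. The curve is not contained in $V$, so it avoids $U$ by \eqref{eq:trapped}. The outgoing half-line then starts where $f>1$, and ends at a critical point outside $V$. Hence the output represents a class in $I$.

Suppose that an input is of the second kind, and use $-f$ for the output. The curve meets $U$, so it lies in $V$. The outgoing half-line stays in $V$, and ends at a critical point in $U$. Hence the output represents a class in $W$.

This proves (i) and, since $a \in W$, the first part of (ii). For a product with one input of each kind, the curve would have to meet both $U$ and $M \setminus V$. That contradicts \eqref{eq:trapped}, so the product is zero.
\end{proof}

\subsection{The invariant}
For nondegenerate $H$, set
\begin{equation}
h(H) = D\big( (\QH,c(\cdot,H)) \xrightarrow{\;x \,\mapsto\, x \ast a\;} (\QH,c(\cdot,H)) \big).
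\end{equation}
Left multiplication by $S$ commutes with right multiplication by $a$. Hence, by (F3), $h(H)$ depends only on $\phi_H$. Equip $W$ and $A$ with the norms induced by $v$, and consider the inclusion and projection
\begin{equation}
\iota_H: (W,v) \longrightarrow (\QH,c(\cdot,H)), \qquad
\pi_H: (\QH,c(\cdot,H)) \longrightarrow (A,v).
\end{equation}

\begin{lemma} \label{th:factor}
The product with $a$ has rank $r$, and $h(H) = D(\iota_H) + D(\pi_H)$.
\end{lemma}

\begin{proof}
By Lemma \ref{th:support}(ii), the product factors as $\iota_H \circ g \circ \pi_H$ for some $g: A \rightarrow W$. In bases defined over $\bF_p$, the entries of $g$ have nonnegative valuation. Its constant term is the cup product with $a$, which is invertible. So $g$ is an isomorphism with $D(g) = 0$, and Lemma \ref{th:elementary}(iii) applies.
\end{proof}

\begin{lemma} \label{th:upper}
$h(H) \leq r\,\gamma(\phi_H)$.
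\end{lemma}

\begin{proof}
Apply \eqref{eq:triangle} to the pairs $(0,H)$ and $(H,\bar{H})$, with $y = 1$. This gives
\begin{equation}
v(x) + c(1,H) \leq c(x,H) \leq v(x) - c(1,\bar{H}).
\end{equation}
The same inequalities hold for the induced norms on $W$ and on $A$. By Lemma \ref{th:elementary}(ii), $D(\iota_H) \leq -r\,c(1,\bar{H})$ and $D(\pi_H) \leq -r\,c(1,H)$. Add these, and take the infimum over all Hamiltonians with the given time-one map.
\end{proof}

The lower bound is the Lusternik--Schnirelmann inequality for spectral invariants (compare \cite{ginzburg-gurel09, howard}). We include the argument, since we need it to be uniform under perturbations.

\begin{lemma} \label{th:lower}
Let $\phi$ be a Hamiltonian diffeomorphism such that the mod $p$ reduction of $a$ vanishes on a neighbourhood of $\Fix(\phi)$. There is an $h_0>0$ such that $h(H') \geq h_0$ for all nondegenerate $H'$ with $\phi_{H'}$ sufficiently $C^0$-close to $\phi$.
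\end{lemma}

\begin{proof}
Choose $f: M \rightarrow [0,1]$ which is zero on an open neighbourhood $O$ of $\Fix(\phi)$, and such that $a$ vanishes on $\{f<1\}$. Take a Morse function $f_0$ with $|f_0-f| \leq 1/4$. Then $a$ vanishes on $\{f_0<3/4\}$, so (F1) gives
\begin{equation} \label{eq:bump}
c(a,\epsilon f) \geq c(a,\epsilon f_0) - \epsilon/4 \geq \epsilon/2
\end{equation}
for small $\epsilon$.

Outside $O$, the map $\phi$ moves every point by a definite amount. We can therefore fix $\epsilon$, and a $C^0$-neighbourhood of $\phi$, so that $\phi_{H'}\phi_{\rho f}$ has no fixed points outside $O$, whenever $\rho \in [0,\epsilon]$ and $\phi_{H'}$ lies in that neighbourhood. The Hamiltonians $H' \# \rho f$ are then all nondegenerate, with the same orbits and actions. For $y \neq 0$, the function $\rho \mapsto c(y,H' \# \rho f)$ is continuous and takes values in a countable set, so it is constant. Using \eqref{eq:triangle} and \eqref{eq:bump},
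\begin{equation}
c(x \ast a,H') = c(x \ast a,H' \# \epsilon f) \geq c(x,H') + \epsilon/2.
\end{equation}
By Lemma \ref{th:elementary}(i), we can take $h_0 = r\epsilon/2$.
\end{proof}

\subsection{Passing to the $p$-th iterate}
For nondegenerate $H$, write
\begin{equation}
G(H) = 2B(H) + h(H).
\end{equation}
This depends only on $\phi_H$, and satisfies $G(H) \geq h(H)$.

\begin{proposition} \label{th:iteration}
If $H$ and $H^{(p)}$ are nondegenerate, then $G(H^{(p)}) \geq p\,G(H)$.
\end{proposition}

\begin{proof}
We use the notation of (F5). Consider the inclusion and projection
\begin{equation} \label{eq:tate-maps}
j: (\hat{W},v) \longrightarrow (\widehat{\QH},\hat{c}), \qquad
q: (\widehat{\QH},\hat{c}) \longrightarrow (\hat{A},v).
\end{equation}
We will first compute $D(j)$ and $D(q)$ in terms of $H$, and then estimate them in terms of $H^{(p)}$.

Because $\QSt$ is Frobenius-semilinear, it extends to a $\hat\Lambda$-linear map
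\begin{equation}
Q: \QH^{(p)} \longrightarrow \widehat{\QH}, \qquad x \mapsto \QSt(x), \quad \theta x \mapsto \theta\QSt(x).
\end{equation}
This map is an isometry in two senses. If the source has the norm obtained from $c(\cdot,H)$ and the target has the norm $\hat{c}$, that is the statement of (F6). If both sides have the norms obtained from $v$, the matrix of $Q$ has entries of nonnegative valuation, and its constant term is given by the total Steenrod power. That power takes a homogeneous class $x$ to a nonzero multiple of $t^{(p-1)|x|/2}x$, plus terms of higher degree in $H^*(M)$. The constant term is therefore invertible over $\bF_p((t))$, so $Q$ is again an isometry.

By Lemma \ref{th:support}(i) and a dimension count, $Q(W^{(p)}) = \hat{W}$ and $Q(I^{(p)}) = \hat{I}$. Hence $Q$ identifies $\iota_H^{(p)}$ with $j$ and $\pi_H^{(p)}$ with $q$, as maps of normed spaces. From \eqref{eq:frobenius} and (F6),
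\begin{equation} \label{eq:tate-values}
D(j) = 2p\,D(\iota_H), \qquad D(q) = 2p\,D(\pi_H), \qquad D(\hat{d}) = 2p\,B(H).
\end{equation}

Next, compose the PSS maps \eqref{eq:pss} for $H^{(p)}$ with the inclusion of $W$ and the projection to $A$. This gives $\iota: W \rightarrow C$ and $\pi: C \rightarrow A$, which induce $\iota_{H^{(p)}}$ and $\pi_{H^{(p)}}$ on cohomology. By (F5), they have deformations $\hat\iota$ and $\hat\pi$ which induce \eqref{eq:tate-maps}. Both $\hat{C}$ and its cohomology have twice the dimension of their non-equivariant counterparts, so $\rk(\hat{d}) = 2\,\rk(d)$. It follows that $(\hat{d},\hat\iota)$ and $(\hat{d},\hat\pi)$ have rank $2(\rk(d)+r)$, which is twice that of $(d,\iota)$ and $(d,\pi)$. Lemmas \ref{th:complex} and \ref{th:specialize} now give
\begin{equation}
\begin{aligned}
& D(\hat{d}) + D(j) = D(\hat{d},\hat\iota) \leq 2D(d,\iota) = 2B(H^{(p)}) + 2D(\iota_{H^{(p)}}), \\
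& D(\hat{d}) + D(q) = D(\hat{d},\hat\pi) \leq 2D(d,\pi) = 2B(H^{(p)}) + 2D(\pi_{H^{(p)}}).
\end{aligned}
\end{equation}
Add the two lines. By \eqref{eq:tate-values} and Lemma \ref{th:factor}, the outcome is $2p\,G(H) \leq 2G(H^{(p)})$.
\end{proof}

\subsection{Proof of Theorem \ref{th:torsion}}
If $Z = M$, then $a = \pm 1$, and the statement is that $\phi$ has a fixed point, which follows from \eqref{eq:pss}. Let $Z \neq M$, and suppose that $a$ restricts to zero in $H^*(\Fix(\phi);\bQ)$. The fixed locus is a closed symplectic submanifold, and the integral restriction of $a$ is torsion. Let $n_\phi$ be the order of $\phi$. Choose a large prime $p$, not dividing $n_\phi$, for which that restriction is zero mod $p$. Then Lemma \ref{th:lower} applies to $\phi$, and provides a number $h_0>0$.

Take a $\phi$-invariant function $b$ on $M$ whose restriction to $\Fix(\phi)$ is Morse. One gets such a function by extending a Morse function and averaging. Its Hamiltonian flow $\psi^\delta$ commutes with $\phi$. We claim that there is a $\delta_0>0$ such that, for $0<\delta \leq \delta_0$ and $l$ coprime to $n_\phi$,
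\begin{equation} \label{eq:perturbed}
\text{$\phi^l\psi^\delta$ is nondegenerate, with fixed point set $\mathrm{Crit}(b|\Fix(\phi))$.}
\end{equation}
Indeed, a fixed point of $\phi^l\psi^\delta$ is fixed by $\psi^{n_\phi\delta}$. A smooth flow on a closed manifold has no nonconstant orbits of arbitrarily small period. So for small $\delta$, our point is critical for $b$, and lies in $\Fix(\phi^l) = \Fix(\phi)$. Conversely, invariance implies that critical points of $b|\Fix(\phi)$ are critical for $b$. At such a point, the derivative of $\phi^l\psi^\delta$ preserves the tangent space of $\Fix(\phi)$ and its symplectic complement. On the first, it has no eigenvalue $1$ because of the Morse condition. On the second, it is close to the derivative of $\phi^l$, which has no eigenvalue $1$ there. Since there are only finitely many maps $\phi^l$, the claim follows.

Write $\phi = \phi_H$ and $H_\delta = H \# \delta b$. For $0<\delta \leq \delta_0$, both the number of fixed points and $\|H_\delta\|$ are bounded. By (F2) and Lemma \ref{th:upper}, there is a constant $C_0$ with
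\begin{equation}
G(H_\delta) \leq C_0 \quad \text{for all $0<\delta \leq \delta_0$.}
\end{equation}

Take $m$ such that $k = p^m$ is congruent to $1$ modulo $n_\phi$. Then take $\delta \leq \delta_0/k$ so small that $h(H_\delta) \geq h_0$. By \eqref{eq:perturbed}, the iterates of $H_\delta$ of orders $1,p,\dots,p^m$ are all nondegenerate. The last one has time-one map $\phi^k\psi^{k\delta} = \phi\psi^{k\delta}$, the same as $H_{k\delta}$. Applying Proposition \ref{th:iteration} $m$ times gives
\begin{equation}
p^m h_0 \leq p^m G(H_\delta) \leq G(H_\delta^{(k)}) = G(H_{k\delta}) \leq C_0.
\end{equation}
Neither $h_0$ nor $C_0$ depends on $m$, and $m$ can be arbitrarily large. This is a contradiction. \qed

\subsection{Proof of Theorem \ref{th:growth}}
Write $\phi = \phi_H$. Choose $p$ larger than the minimal periods of all periodic points. We also require that at each fixed point, no eigenvalue of $D\phi$ other than $1$ is a root of unity of $p$-power order. For $k = p^m$, we then have $\Fix(\phi^k) = \Fix(\phi)$. By \cite{ginzburg-gurel10}, the dimension of the local Floer cohomology at each fixed point is the same for $\phi^k$ as for $\phi$. Hence $N(\phi^k) \leq N_0$, with $N_0$ independent of $m$. Since $a$ has positive degree and $\Fix(\phi)$ is finite, Lemma \ref{th:lower} provides an $h_0>0$.

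Fix $k = p^m$. Perturbing $\phi$ creates short bars, and we need to control their total length. Near a fixed point, choose cotangent coordinates on $(M \times M,-\omega \oplus \omega)$ in which the diagonal is the zero-section, and the fibres are transverse to the graph of $\phi$. That graph is then given by $dS$, for a function $S$ with a single critical point. Replace $S$ by $S - \chi\ell$, where $\ell$ is linear, and $\chi$ is a fixed cutoff function equal to $1$ near the critical point. For small $\ell$ this defines a new Hamiltonian diffeomorphism, whose fixed points in the chart are the solutions of $dS = \ell$.

By Lemma \ref{th:few}, for each small $\epsilon$ we can choose $\ell$ to be a regular value with $|\ell| \leq \epsilon$, which has $O(\epsilon^{-1/2})$ preimages. Doing this at every fixed point yields a nondegenerate Hamiltonian $H'$ with
\begin{equation} \label{eq:good-perturbation}
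\|H'-H\| = O(\epsilon), \qquad \mathrm{dist}_{C^1}(\phi',\phi) = O(\epsilon), \qquad \#\Fix(\phi') = O(\epsilon^{-1/2}),
\end{equation}
where $\phi' = \phi_{H'}$.

For small $\epsilon$, any fixed point $y$ of $(\phi')^k$ is close to a fixed point $x$ of $\phi$. With $L = D\phi_x$, one has in local coordinates, as in \cite{shub-sullivan},
\begin{equation}
(\phi')^k(y) - y = \big(1 + L + \cdots + L^{k-1} + o(1)\big)\big(\phi'(y) - y\big).
\end{equation}
The matrix is invertible by our choice of $p$, so $\Fix((\phi')^k) = \Fix(\phi')$. The eigenvalues of $D\phi'_y$ are different from $1$ and close to those of $L$, so none of them is a $k$-th root of unity. Hence the iterates of $H'$ of orders $1,p,\dots,p^m$ are nondegenerate, and Proposition \ref{th:iteration} gives
\begin{equation} \label{eq:final}
k h_0 \leq k\,G(H') \leq 2B(H'^{(k)}) + h(H'^{(k)}).
\end{equation}

The complex of $H'^{(k)}$ has $O(\epsilon^{-1/2})$ bars. By (F2) and \eqref{eq:good-perturbation}, each $\beta_i(H'^{(k)})$ is within $O(k\epsilon)$ of $\beta_i(H^{(k)})$, and at most $N_0/2$ of the latter numbers are nonzero. Together with Lemma \ref{th:upper}, this yields
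\begin{equation}
2B(H'^{(k)}) \leq N_0\,\beta(\phi^k) + O(k\epsilon^{1/2}), \qquad
h(H'^{(k)}) \leq r\,\gamma(\phi^k) + O(k\epsilon).
\end{equation}
Insert these bounds into \eqref{eq:final} and let $\epsilon \rightarrow 0$, keeping $k$ fixed. The result is
\begin{equation}
p^m h_0 \leq N_0\,\beta(\phi^{p^m}) + r\,\gamma(\phi^{p^m}),
\end{equation}
which proves \eqref{eq:growth} with $\kappa = h_0/(N_0+r)$. \qed

\appendix
\section{Auxiliary facts}
This appendix contains the two statements used above which do not involve Floer theory. The first is where projectivity enters Corollaries \ref{th:projective} and \ref{th:sublinear}.

\begin{lemma} \label{th:mrc}
Let $M$ be a complex projective manifold with a K\"ahler form. A very general fibre of its MRC fibration is admissible.
\end{lemma}

\begin{proof}
By \cite{campana, kmm} (see also \cite[Section IV.5]{kollar96}), there are a dense Zariski open subset $M^0 \subset M$ and a proper morphism $M^0 \rightarrow Y^0$ with rationally connected fibres, such that a very general fibre $Z$ contains every rational curve in $M$ which meets it. This is Definition \ref{th:admissible}(i), for the given complex structure. After shrinking $Y^0$, we may assume that it is smooth and that the morphism is smooth.

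We use two theorems of Deligne. The image of $H^*(M;\bQ) \rightarrow H^*(Z;\bQ)$ is the subspace of invariants under the monodromy action of $\pi_1(Y^0)$ \cite[Th\'eor\`eme 4.1.1]{deligne}, and that action is semisimple \cite[Th\'eor\`eme 4.2.6]{deligne}. The intersection pairing of $Z$ is monodromy invariant, so the invariants are orthogonal to the sum of the nontrivial irreducible subrepresentations. The pairing is therefore nondegenerate on the invariants. If $x \cup a = 0$, then $\int_Z x \cup y = 0$ for all $y \in H^*(M;\bQ)$, and hence $x|Z = 0$.
\end{proof}

The second statement is a simple case of Yomdin's quantitative Sard theory \cite{yomdin-comte}, and we use his method of polynomial approximation.

\begin{lemma} \label{th:few}
Let $F$ be a smooth map from a closed cube in $\bR^N$ to $\bR^N$. As $\epsilon \rightarrow 0$, there are regular values $\ell$ with $|\ell| \leq \epsilon$ and $\#F^{-1}(\ell) = O(\epsilon^{-1/2})$.
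\end{lemma}

\begin{proof}
Divide the domain into $O(\epsilon^{-1/2})$ cubes of side at most $\epsilon^{1/(2N)}$, and rescale one of them to unit size. By Taylor's theorem, the rescaled map is $P+R$, where $P$ is a polynomial map of degree less than $2N$, and $\|R\|_{C^1} = O(\epsilon)$. On the set where $|F| \leq \epsilon$ we have $|P| = O(\epsilon)$.

The Jacobian of $P+R$ is bounded by a finite sum of terms $O(\epsilon^{N-j})|\Delta|$, where $\Delta$ is a $j \times j$ minor of $DP$. To integrate $|\Delta|$, freeze the $N-j$ variables not involved in that minor. This leaves a polynomial map $\bR^j \rightarrow \bR^j$, each value of which has at most $(2N)^j$ nondegenerate preimages by B\'ezout's theorem. By the area formula, the integral of $|\Delta|$ over our set is $O(\epsilon^j)$.

Each cube therefore contributes $O(\epsilon^N)$ to the integral of the absolute value of the Jacobian, which is unaffected by the rescaling. Summing over the cubes and using the area formula again,
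\begin{equation}
\int_{|\ell| \leq \epsilon} \#F^{-1}(\ell)\, d\ell = \int_{|F| \leq \epsilon} |\det DF| = O(\epsilon^{N-1/2}).
\end{equation}
Almost every $\ell$ is a regular value, so the result follows.
\end{proof}

\end{document}
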